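\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Ball}{\mathcal B}
\newcommand{\Ct}{\mathsf C}
\newcommand{\K}{\mathsf K}
\newcommand{\Q}{\mathsf Q}
\newcommand{\St}{\mathsf S}
\newcommand{\x}{{\bf x}}
\newcommand{\vv}{{\bf v}}
\newcommand{\I}{{\bf I}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\M}{{\bf M}}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bS}{{\bm\Sigma}}
\newcommand{\bPhi}{{\bm\Phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[1]{\langle #1\rangle}

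\title{Clustering Arbitrary Subspaces and Gaussian Mixtures\\ with Generic Weights in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random projection keeps low-dimensional subspaces apart, but this does not say how to find them from unlabeled data. Known algorithms for arbitrary subspaces, and for arbitrary Gaussian mixtures, take time at least exponential in the number of clusters. We prove that a slight random perturbation of the mixing weights removes this barrier, even though all means and covariances remain worst-case. The mixture can then be learned in time quasi-polynomial in the dimension, the number of components, the condition number and the inverse accuracy. In the same time it can be clustered whenever the overlaps of its components are polynomially small, which is the statistically necessary order. As a consequence, noisy subspaces can be clustered at the statistical threshold up to a constant factor, and noiseless $d$-dimensional subspaces can be clustered after compression to $d+1$ coordinates. The proof rests on a list-decoding theorem: a Gaussian of random weight can be found among arbitrary outliers that do not depend on this weight.
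\end{abstract}

\section{Introduction}

This paper concerns the cost of clustering data drawn from a union of subspaces or, more generally, from a Gaussian mixture. It shows that, for generic cluster proportions, clusters that can be reliably told apart can also be found in quasi-polynomial time.

\subsection{Motivation}

Compressed subspace clustering reduces the dimension of the data by a random matrix and then clusters the result. Li, Liu and Gu \cite{LLG} proved that a Gaussian matrix with $O(d+\ln L)$ rows nearly preserves the distances between $L$ subspaces of dimension $d$. Their aim was a guarantee for clustering that does not depend on a particular algorithm.

Their theorem covers every arrangement of subspaces, but the available algorithms do not, with or without compression. The standard polynomial-time guarantees need nearly orthogonal subspaces. For arbitrary arrangements the known running times are at least exponential in $L$. Compression adds a further difficulty, because it turns isotropic clusters into anisotropic ones. The natural model closed under compression is a mixture of Gaussians with arbitrary covariances, and for that model there is an exponential statistical query lower bound \cite{DKS17}.

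The hard instances rely on precise cancellation between the moments of different components. We show that a small uncertainty in the cluster proportions is enough to rule out exponential hardness, whatever the components are.

\subsection{Main Results}

\begin{defi}[Overlap]
The overlap of two probability densities is $\ov(\Gamma,\Gamma')=\int\min(\Gamma,\Gamma')$.
\end{defi}

\begin{defi}[Generic weights]\label{def-generic}
Let $\alpha,\rho\in(0,1/2]$. Random weights $\pi_1,\dots,\pi_L$ are $(\alpha,\rho)$-generic if $\pi_i=w_i/\sum_jw_j$, where the $w_i$ are independent, each has a density bounded by $1/\rho$, and almost surely $w_i\ge\alpha$ and $\sum_jw_j\le2$.
\end{defi}

For example, take any probability vector $(\pi_i^0)$ and any $\rho\le1/(2L)$, and let $w_i$ be uniform on $[\pi_i^0+\rho,\pi_i^0+2\rho]$. The resulting weights are $(\rho,\rho)$-generic. In general $\pi_i\ge\alpha/2$ and $L\le2/\alpha$.

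\begin{thm}\label{thm-main}
There is an absolute constant $C_1$ with the following property. Let $\Gamma_i=\Nm(\bmu_i,\bS_i)$, $i=1,\dots,L$, be any Gaussians in $\RR^N$ with
\begin{equation}\label{eq-bounds}
\|\bmu_i\|\le1,\qquad \kappa^{-1}\I\preceq\bS_i\preceq\I .
\end{equation}
Let $p=\sum_i\pi_i\Gamma_i$ have $(\alpha,\rho)$-generic weights, let $\eps\in(0,1/2]$, and put
\[
\ell=\ln\frac{N\kappa}{\alpha\rho\eps}.
\]
There is an algorithm that, given $\kappa,\alpha,\rho,\eps$ and independent samples from $p$, uses $\exp(\ell^{O(1)})$ samples and time and achieves the following with probability at least $1-\eps$.
\begin{enumerate}
\item[(a)] It returns an explicit function $\hat p\ge0$ with $\|\hat p-p\|_1\le\eps$.
\item[(b)] If $\ov(\Gamma_i,\Gamma_j)\le(\alpha\eps)^{C_1}$ for all $i\ne j$, it also returns $L$ weighted Gaussians that satisfy, after relabeling, $\|\hat\pi_i\hat\Gamma_i-\pi_i\Gamma_i\|_1\le\eps\pi_i$ for every $i$.
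\end{enumerate}
The probability is over the weights, the samples and the coins of the algorithm.
\end{thm}

The weights are drawn once, and the algorithm knows neither their values nor their law. In case (b), assigning $\x$ to the largest $\hat\pi_i\hat\Gamma_i(\x)$ gives an error within $2\eps$ of the Bayes error. Every classifier errs with probability at least $\frac\alpha2\ov(\Gamma_i,\Gamma_j)$. So the hypothesis of (b) holds as soon as some classifier has error at most $(\alpha\eps)^{C_1+1}$.

\subsection{Our Contribution}

To our knowledge, Theorem \ref{thm-main} is the first guarantee subexponential in $L$ that allows arbitrary means and covariances. It perturbs only $L$ scalars, and the perturbation may be quasi-polynomially small.

The theorem has three limitations. It says nothing about a prescribed weight vector, such as exactly equal weights. The condition number enters through $\ell$. The power of $\ell$ is a large absolute constant, so the algorithm is not a practical one.

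\subsubsection{Comparison with Guarantees for Subspace Clustering}

For $d$-dimensional subspaces with principal angles $\theta_1,\dots,\theta_d$, the squared projection distance is $\dist^2=\sum_q\sin^2\theta_q$. The analyses of sparse and thresholding-based subspace clustering \cite{SC,HB}, and of their compressed versions \cite{HTB}, require $\dist^2\ge(1-o(1))d$. Isotropic distributions on hyperplanes admit subexponential \cite{CLS} and quasi-polynomial \cite{DK20} algorithms. For arbitrary subspaces, Anderson et al.\ \cite{ABBKS} obtain time $N^{O(1)}F(1/\pi_{\min})$, where their bound on $F$ is a tower of four exponentials. For generic weights, Corollary \ref{cor-sub} below is quasi-polynomial in all parameters and reaches the statistical threshold up to a constant.

\subsubsection{Comparison with Algorithms for Gaussian Mixtures}

General mixtures can be learned in polynomial time for fixed $L$ \cite{MV,BDJ}. For growing $L$, efficient algorithms are known when the covariance is the identity \cite{DK20,LL,DD}. Buhai and Steurer \cite{BS} asked whether mixtures with a common unknown covariance and overlap $\pi_{\min}^{C}$ can be clustered in time $N^{O(\log(1/\pi_{\min}))}$. They gave a quasi-polynomial algorithm for collinear means. For generic weights, Theorem \ref{thm-main}(b) works at that overlap without a common covariance, at the price of a larger power of the logarithm. The smoothed model of \cite{GHK} perturbs the means and covariances, which destroys a subspace structure. Table \ref{tab} summarizes the comparison.

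\begin{table}[t]
\centering\small
\caption{Guarantees for finding the components of a mixture.}\label{tab}
\begin{tabular}{lllll}
\toprule
 & components & weights & separation & time\\
\midrule
\cite{SC,HB,HTB} & subspaces & fixed & nearly orthogonal & polynomial\\
\cite{ABBKS} & zero mean & fixed & depends on $\pi_{\min}$ & $N^{O(1)}F(1/\pi_{\min})$\\
\cite{BS} & common $\bS$, collinear & fixed & overlap $\pi_{\min}^{C}$ & quasi-polynomial\\
\cite{GHK} & perturbed, $N\ge CL^2$ & fixed & none & polynomial\\
this work & arbitrary & perturbed & overlap $(\alpha\eps)^{C}$ & quasi-polynomial\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Organization}

Section \ref{sec-top} states the two core results, Lemma \ref{lem-linear} and Theorem \ref{thm-list}, and derives Theorem \ref{thm-main}. Section \ref{sec-tools} collects auxiliary estimates. Sections \ref{sec-linear} and \ref{sec-list} prove the core results. Section \ref{sec-related} discusses lower bounds and the origins of the techniques, and Section \ref{sec-concl} concludes. The remaining proofs are in the Appendix.

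\subsection{Notations}

We identify a measure with its density when it has one. The total mass of a measure $P$ is $|P|$, and a sample from $P$ means a sample from $P/|P|$. For matrices, $\|\cdot\|_{\rm F}$ and $\|\cdot\|_{\rm op}$ are the Frobenius and operator norms. For vectors and tensors, $\|\cdot\|$ is the Euclidean norm. For functions, $\|\cdot\|$ and $\ip{\cdot,\cdot}$ refer to $L^2(\gamma)$, where $\gamma=\Nm({\bf 0},\I)$, while $\|\cdot\|_1$ refers to Lebesgue measure. The polynomials of degree at most $D$ form the space $\Pol_D$, and $f^{[j]}$ is the Hermite component of $f$ of degree $j$. The letters $c,C$ denote positive absolute constants. Running times count real arithmetic operations, and we allow exact Gaussian and uniform sampling and spectral decompositions.

\section{Learning Mixtures with Generic Weights}\label{sec-top}

\subsection{Preliminary}

Put $k=\lceil\ln(2/\alpha)\rceil$ and $R=C_0\sqrt k$, where $C_0\ge10^4$ is an absolute constant fixed in Section \ref{sec-step}. Let $V$ be the Euclidean space of pairs $a=(\bmu,\Z)$ with $\Z$ symmetric and $\|a\|^2=\|\bmu\|^2+\|\Z\|_{\rm F}^2$. Write
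\[
\Gamma_a=\Nm(\bmu,\I+\Z),\qquad\varphi_a=\Gamma_a/\gamma .
\]
We call $a$ \emph{admissible} if $\|a\|\le3R$ and $\|\Z\|_{\rm op}\le1/10$. We call it \emph{small} if $\|a\|\le R/3$ and $\|\Z\|_{\rm op}\le1/300$.

\begin{defi}
A Gaussian $G=\Nm({\bf m},\M)$ \emph{fits} a Gaussian $\Gamma$ if the map $\x\mapsto\M^{-1/2}(\x-{\bf m})$ sends $\Gamma$ to some $\Gamma_a$ with $\|a\|\le R$ and $\|\Z\|_{\rm op}\le1/100$.
\end{defi}

Outliers can make ordinary moments arbitrarily large, so we use the following substitute.

\begin{defi}[Filtered moments]
Fix a degree $D$ and a number $\Theta\ge8$. Let $\Ball$ be the centered ball of radius $B=10(\sqrt N+R+\sqrt{\ln\Theta})$. For a measure $P$ with $|P|\le2$, define
\[
f_P=\operatorname*{argmin}_{f\in\Pol_D}\ \int_\Ball\ln(1+e^{-f})\,dP+\frac{\Theta^2}2\|f\|^2,\qquad h_P=\Theta^2f_P .
\]
\end{defi}

Let $\chi(y)=1/(1+e^y)$. The optimality condition and comparison with $f=0$ give
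\begin{equation}\label{eq-opt}
\ip{h_P,g}=\int_\Ball\chi(f_P)\,g\,dP\quad(g\in\Pol_D),\qquad\|h_P\|\le2\Theta .
\end{equation}
Thus $h_P$ lists the Hermite moments of a reweighted version of $P$. Concentration of the Gaussian norm shows that, for admissible $a$,
\begin{equation}\label{eq-ball}
\Gamma_a(\Ball^c)\le e^{-R^2}\Theta^{-2}.
\end{equation}

\subsection{Theoretical Results}

Although the filter is nonlinear, the lower half of its output responds almost linearly to the addition of a Gaussian. This holds for every background measure.

\begin{lem}\label{lem-linear}
Let $a$ be admissible, let $t\ge9R^2$ be an integer, and take $D=2t+2$ and $\Theta=R^{18t}$. For every measure $\nu$ and every $w\ge0$ with $|\nu|+w\le2$,
\[
\Big\|h_{\nu+w\Gamma_a}^{[j]}-h_\nu^{[j]}-\frac w2\varphi_a^{[j]}\Big\|\le R^{-8t},\qquad j\le t+1 .
\]
\end{lem}

Hence $\nu$ can cancel the moments of the Gaussian only for $w$ in a very short interval. The next theorem turns this fact into an algorithm.

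\begin{thm}\label{thm-list}
Let $\Gamma$ be a Gaussian satisfying \eqref{eq-bounds}, and let $\nu$ be any fixed finite measure on $\RR^N$. Let $w\in[\alpha,2-|\nu|]$ be random with density at most $1/\rho$. There is an algorithm that, given $\kappa,\alpha,\rho,\eps$ and samples from $\nu+w\Gamma$, runs in time $\exp(\ell^{O(1)})$ and returns a list of Gaussians. With probability at least $1-\eps$, one of them fits $\Gamma$.
\end{thm}

For unions of subspaces, Theorem \ref{thm-main} takes the following form.

\begin{cor}\label{cor-sub}
Let $\X_1,\dots,\X_L\subset\RR^N$ be $d$-dimensional subspaces with orthogonal projectors ${\bf P}_i$. Let cluster $i$ have law $\Nm({\bf 0},{\bf P}_i+\sigma^2\I)$ with $0\le\sigma\le\kappa$, and let the weights be $(\alpha,\rho)$-generic. Let $\bPhi\in\RR^{n\times N}$, $n\le N$, have independent $\Nm(0,1/n)$ entries. In each case below, with probability at least $1-\eps$, a classifier with error at most $\eps$ up to relabeling can be learned from unlabeled data in time $\exp(\ell^{O(1)})$.
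\begin{enumerate}
\item[(i)] The data are uncompressed, $\sigma\ge1/\kappa$, and the principal angles of every pair satisfy
\[
\sum_{q=1}^d\ln\Big(1+\frac{\sin^2\theta_q}{4\sigma^2(1+\sigma^2)}\Big)\ge C\ln\frac1{\alpha\eps}.
\]
\item[(ii)] Only $\bPhi\x$ is observed, $\sigma=0$, $n\ge d+1$, and every pair has $\dist\ge1/\kappa$.
\item[(iii)] Only $\bPhi\x$ is observed, $n\ge C(d+\ln\frac1{\alpha\eps})$, and every pair has $\dist^2\ge C(1+\sigma^2N/n)^2\ln\frac1{\alpha\eps}$.
\end{enumerate}
If $\eps\le\alpha^2/16$, the inequality in (i) with $1/3$ in place of $C$ is necessary for any classifier to have error at most $\eps$.
\end{cor}

The proof is given in Appendix \ref{app-cor}.

\subsection{Proof of Theorem \ref{thm-main}}

We use Theorem \ref{thm-list} together with Lemmas \ref{lem-std} and \ref{lem-phi} of Section \ref{sec-tools}. Put $\omega=(\alpha\eps)^{C_1}$. Run the algorithm of Theorem \ref{thm-list} with failure probability $\alpha\eps/4$. For each $i$, condition on the $w_j$ with $j\ne i$ and take $\nu=\sum_{j\ne i}w_j\Gamma_j$. By a union bound, with probability at least $1-\eps/2$ the list $G_1,\dots,G_Y$ contains a fit for every $\Gamma_i$. All averages below use $\exp(\ell^{O(1)})$ fresh draws. By Chebyshev's inequality, they all reach the stated accuracy except with total probability $\eps/2$.

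\textbf{Step 1) The density.}
Let $\bar G=\frac1Y\sum_sG_s$, so that $G_s\le Y\bar G$. Let $\psi$ be the vector of all functions $G_sH/\bar G$, where $H$ runs through the orthonormal Hermite polynomials of $G_s$ of degree at most $D$. If $G_s$ fits $\Gamma_i$ and $f$ is the truncation of $\Gamma_i/G_s$ to degree $D$, then Lemma \ref{lem-phi}(a) gives
\[
\|(\Gamma_i-G_sf)/\bar G\|_{L^2(\bar G)}^2\le Y2^{-D}e^{3R^2}.
\]
Thus, for some $D=O(R^2+\ln(Y/\omega))$, there is a vector ${\bf c}$ with $\|{\bf c}\|\le e^{2R^2}$ and $\|{\bf c}^{\rm T}\psi-p/\bar G\|_{L^2(\bar G)}\le\omega/2$.

Up to an additive constant, the square of this norm is $\E_{\bar G}({\bf c}^{\rm T}\psi)^2-2\E_p({\bf c}^{\rm T}\psi)$. Each coordinate of $\psi$ has fourth moment at most $Y^39^D$ under $\bar G$, and $\|p/\bar G\|^2_{L^2(\bar G)}\le Ye^{3R^2}$. So the coefficients of this quadratic are expectations of variables with variance $\exp(\ell^{O(1)})$. Estimate them until the quadratic is known within $\omega^2/8$ on the ball $\|{\bf c}\|\le e^{2R^2}$. The empirical quadratic is convex. Minimize it on the ball within $\omega^2/8$, and let $\hat p$ be the positive part of $\bar G\,\hat{\bf c}^{\rm T}\psi$. Then $\|\hat p-p\|_1\le\omega$, which proves (a).

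\textbf{Step 2) Refining the list.}
Assume the hypothesis of (b). Write $A\lesssim A'$ for $A\le\alpha^{-C}A'$ with $C$ independent of $C_1$. In particular $L\lesssim1$ and $e^{R^2}\lesssim1$. We take $C_1$ large enough for all comparisons below. Let
\[
\mathcal E_i=\{|\ln(\hat p/(\pi_i\Gamma_i))|\le\omega^{1/4}\}.
\]
Each of the sets $\{\Gamma_j>\sqrt\omega\,\Gamma_i\}$, $j\ne i$, and $\{|\hat p-p|>\sqrt\omega\,\Gamma_i\}$ has $\Gamma_i$-measure at most $\sqrt\omega$. Outside them, $|\hat p-\pi_i\Gamma_i|\le2\sqrt\omega\,\Gamma_i$. Hence
\begin{equation}\label{eq-Ei}
\Gamma_i(\mathcal E_i^c)\lesssim\omega^{1/2}.
\end{equation}

For each $G$ in the list, clip $\ln(\hat p/G)$ to $[\ln\omega,-\ln\omega]$. Compute, within $\omega$ in $L^2(G)$, its orthogonal projection $q_G$ onto $\Pol_2$. If $Ge^{q_G}$ is integrable, write it as $\hat\pi\hat\Gamma$ with $\hat\Gamma$ Gaussian. Estimate within $0.1$ the $\hat\Gamma$-measure of
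\[
\mathcal F=\{|\ln(\hat p/(\hat\pi\hat\Gamma))|\le\omega^{1/20}\}.
\]
Accept the candidate if the estimate is at least $0.8$ and $\alpha/4\le\hat\pi\le2$.

Suppose that $G$ fits $\Gamma_i$, and consider the quadratic $v=\ln(\pi_i\Gamma_i/G)$. Lemma \ref{lem-phi}(a) gives $\E_Ge^{|v|}\lesssim1$. Combined with \eqref{eq-Ei} and Cauchy--Schwarz, it also gives $G(\mathcal E_i^c)\lesssim\omega^{1/4}$. So the clipped function is within $\omega^{1/4}$ of $v$ outside a set of $G$-measure $\lesssim\omega^{1/4}$. By H\"older's inequality,
\[
\|q_G-v\|_{L^2(G)}\lesssim\omega^{1/16}\ln(1/\omega)\lesssim\omega^{1/17}.
\]
By Cauchy--Schwarz and Lemmas \ref{lem-std}(a) and \ref{lem-phi}(a), the same bound holds in $L^2(\Gamma_i)$. Lemma \ref{lem-std}(d) then gives $\|\hat\pi\hat\Gamma-\pi_i\Gamma_i\|_1\lesssim\omega^{1/17}$. The set $\mathcal F$ contains $\mathcal E_i\cap\{|q_G-v|\le\omega^{1/20}/2\}$, so $\hat\Gamma(\mathcal F)\ge0.9$ by Chebyshev's inequality. This candidate is therefore accepted.

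\textbf{Step 3) Every accepted candidate is correct.}
For an accepted candidate, $\hat\Gamma(\mathcal F)\ge0.7$ and $\hat\Gamma\lesssim\hat p$ on $\mathcal F$. By \eqref{eq-Ei}, the integral of $\hat p$ outside $\bigcup_i\mathcal E_i$ is $\lesssim\omega^{1/2}$. Hence $\hat\Gamma(\mathcal F\cap\mathcal E_i)\ge1/(2L)$ for some $i$. On this set the quadratic $\ln(\pi_i\Gamma_i/(\hat\pi\hat\Gamma))$ is at most $2\omega^{1/20}$ in absolute value. By Lemma \ref{lem-std}(c), its $L^2(\hat\Gamma)$ norm is $\lesssim\omega^{1/20}$. By Lemma \ref{lem-std}(d),
\[
\|\hat\pi\hat\Gamma-\pi_i\Gamma_i\|_1\le\eps\pi_i/100 .
\]
Two accepted Gaussians therefore have overlap at least $0.9$ if they approximate the same component, and at most $0.1$ otherwise. Estimate these overlaps and keep one candidate from each group. This proves (b). \qed

\section{Inequalities for Gaussian Distributions and Tensors}\label{sec-tools}

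We first recall some classical facts.

\begin{lem}\label{lem-std}
Let $G$ be a Gaussian distribution.
\begin{enumerate}
\item[(a)] If $f\in\Pol_D$, then $\|f\|_{L^4(G)}\le3^{D/2}\|f\|_{L^2(G)}$ and $\|f\|_{L^2(G)}\le3^D\|f\|_{L^1(G)}$.
\item[(b)] If $y=\vv^{\rm T}\x+\x^{\rm T}{\bf A}\x-\tr{\bf A}$ and $s\ge2$, then $\|y\|_{L^s(\gamma)}\le C\sqrt s\,(\|\vv\|+\|{\bf A}\|_{\rm F})+Cs\|{\bf A}\|_{\rm op}$.
\item[(c)] If $0\ne q\in\Pol_2$, then $G(|q|\le\eta\|q\|_{L^2(G)})\le C\sqrt\eta$ for all $\eta>0$.
\item[(d)] If $q\in\Pol_2$ and $\|q\|_{L^2(G)}\le c$, then $\E_G|e^q-1|\le C\|q\|_{L^2(G)}$.
\end{enumerate}
\end{lem}

Part (a) is hypercontractivity \cite{Janson}, (b) is the moment form of the Hanson--Wright inequality \cite{HW}, and (c) is the Carbery--Wright inequality \cite{CW}. Part (d) follows from (b) by summing the exponential series.

The next lemma says that the Hermite components of a Gaussian decay exponentially, and that a spectral deviation prevents any faster decay.

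\begin{lem}\label{lem-phi}
Let $a=(\bmu,\Z)$ with $\|\Z\|_{\rm op}\le1/10$.
\begin{enumerate}
\item[(a)] Both $\sum_j2^j\|\varphi_a^{[j]}\|^2$ and $\E_\gamma\varphi_a^{-1}$ are at most $e^{3\|a\|^2}$.
\item[(b)] If $\|\Z\|_{\rm op}\ge1/300$ and $t\ge\|\bmu\|^2$ is an integer, then $\|\varphi_a^{[j]}\|\ge1800^{-t}$ for some $j\in\{t,t+1\}$.
\end{enumerate}
\end{lem}

We pass from polynomials on $\RR^N$ to tensors over $V$ by a Taylor expansion.

\begin{lem}\label{lem-taylor}
There are explicit linear maps $f\mapsto T_r[f]\in V^{\otimes r}$ such that, for $f\in\Pol_D$,
\[
\E_{\Gamma_a}f=\sum_{r=0}^D\ip{T_r[f],a^{\otimes r}},\qquad\|T_r[f]\|\le3^r\|f\| .
\]
If $f=f^{[j]}$, then $T_r[f]=0$ unless $j/2\le r\le j$.
\end{lem}

A \emph{random contraction} is the following random linear map $\Ct:V^{\otimes r}\to V$. Choose $\iota$ uniformly in $\{0,\dots,r-1\}$. Contract the first $\iota$ slots with independent standard Gaussian vectors $g_1,\dots,g_\iota\in V$. Contract the last $r-\iota-1$ slots with an independent standard Gaussian tensor, which is a scalar if $\iota=r-1$. In the \emph{guided} version, used only in the analysis, each $g_i$ has covariance ${\rm Id}+\Lambda^2u\otimes u$ instead.

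\begin{lem}\label{lem-round}
Let $T,E\in V^{\otimes r}$ with $r\ge1$, and let $u\in V$ be a unit vector with $|\ip{T,u^{\otimes r}}|\ge\beta^r\|T\|>0$. Put $\Lambda=24/\beta$. With probability at least $1/(40r)$, the guided contraction satisfies
\[
\ip{\Ct T,u}\ge\frac{\|\Ct T\|}{10\Lambda}>0,\qquad
\frac{\|\Ct E\|}{\|\Ct T\|}\le\frac{40\cdot9^r\|E\|}{|\ip{T,u^{\otimes r}}|},\qquad
\sum_{i\le\iota}\ip{g_i,u}^2\le16r\Lambda^2 .
\]
\end{lem}

Finally, filtered moments can be computed from data.

\begin{lem}\label{lem-sample}
Let $J=((N+1)(B+D))^D$ and $0<\eta<1$. Suppose that $\hat z\in(0,2]$ is within $\eta/(8J)$ of $|P|$. From $\hat z$ and $S=\lceil(16J/\eta)^2\rceil$ samples, one can compute in time $S^{O(1)}$ a polynomial that is within $\eta$ of $h_P$ with probability at least $3/4$.
\end{lem}

Lemmas \ref{lem-phi}--\ref{lem-sample} are proved in Appendices \ref{app-phi}--\ref{app-sample}.

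\section{Proof of Lemma \ref{lem-linear}}\label{sec-linear}

We first show that adding the Gaussian hardly changes the weights that the filter gives to $\nu$. We then show that the Gaussian itself receives weight close to $1/2$.

Write $P=\nu+w\Gamma_a$, $f=f_P$, $f_0=f_\nu$ and $\Delta=\chi(f)-\chi(f_0)$. By Lemmas \ref{lem-std}(a) and \ref{lem-phi}(a), every $g\in\Pol_D$ satisfies
\begin{equation}\label{eq-H}
\E_{\Gamma_a}g^2\le\|\varphi_a\|\,\|g^2\|\le e^{3t/2}9^{t+1}\|g\|^2\le R^t\|g\|^2 .
\end{equation}
Subtracting the two instances of \eqref{eq-opt} gives
\begin{equation}\label{eq-diff}
\ip{h_P-h_\nu,g}=\int_\Ball\Delta\,g\,d\nu+w\int_\Ball\chi(f)\,g\,d\Gamma_a .
\end{equation}

\textbf{Step 1)}
Take $g=f-f_0$ in \eqref{eq-diff}. Since $\chi$ is decreasing, $\Delta\,(f-f_0)\le0$. Using \eqref{eq-H} and $w\le2$, we obtain
\begin{equation}\label{eq-energy}
\int_\Ball|\Delta|\,|f-f_0|\,d\nu\le2R^{t/2}\|f-f_0\|-\Theta^2\|f-f_0\|^2\le R^t\Theta^{-2}.
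\end{equation}
Since $|\chi'|\le\chi$ and $\chi$ is monotone, we also have $|\Delta|\le|f-f_0|\,(\chi(f)+\chi(f_0))$.

Now let $g\in\Pol_{t+1}$ have norm one. Then $g^2\in\Pol_D$, so \eqref{eq-opt} yields
\[
\int_\Ball(\chi(f)+\chi(f_0))\,g^2\,d\nu\le\ip{h_P+h_\nu,g^2}\le4\Theta\cdot3^{t+1}.
\]
Cauchy--Schwarz and \eqref{eq-energy} now give
\begin{equation}\label{eq-outl}
\Big|\int_\Ball\Delta\,g\,d\nu\Big|\le\big(4\cdot3^{t+1}R^t/\Theta\big)^{1/2}.
\end{equation}

\textbf{Step 2)}
We have $|\chi(f)-\frac12|\le|f|/4$ and $\|f\|\le2/\Theta$. By \eqref{eq-ball} and \eqref{eq-H},
\[
\Big|w\int_\Ball\chi(f)\,g\,d\Gamma_a-\frac w2\ip{\varphi_a,g}\Big|\le\frac{R^t}\Theta+\frac{R^{t/2}}\Theta .
\]
The sum of this bound and \eqref{eq-outl} is at most $R^t\Theta^{-1/2}=R^{-8t}$. Since $g$ was any unit vector in $\Pol_{t+1}$, the lemma follows from \eqref{eq-diff}. \qed

\section{Proof of Theorem \ref{thm-list}}\label{sec-list}

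The algorithm improves an estimate of $\Gamma$ in small steps. Each estimate has a short interval of weights $w$ for which no progress is guaranteed. The difficulty is that the estimate itself depends on $w$. We handle this by bounding how much each step reveals about $w$. Section \ref{sec-body} proves the theorem from a lemma about one step, and Section \ref{sec-step} proves that lemma.

\subsection{Main Body}\label{sec-body}

Put $\beta=R^{-48}$, $\Lambda=24/\beta$ and $\delta=1/(20\Lambda)$.

\begin{lem}\label{lem-step}
Let $t\ge9R^2+\ell$ be an integer. There is a randomized procedure of cost $\exp(t^{O(1)})$ that draws samples from $\nu+w\Gamma_a$ and returns $b\in V$, with the following property. Suppose that $a$ is admissible and not small. Then there are an interval $\mathcal I$ of length at most $4R^{-t}$ and a probability measure $\Q$ on $V$, both independent of $w$, and for each $w\in[\alpha,2-|\nu|]$ a measure $\K_w$ of mass at most one on
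\begin{equation}\label{eq-good}
\{b:\ \|b\|\le2,\ \ip{b,a}\ge\delta\|a\|\},
\end{equation}
such that
\begin{enumerate}
\item[(A)] the law of the output is at least $\exp(-t^{O(1)})\,\K_w$;
\item[(B)] $\K_w\le e^{C\ell^2}\Q$;
\item[(C)] $|\K_w|\ge1/(100t^2)$ whenever $w\notin\mathcal I$.
\end{enumerate}
\end{lem}

It is essential that neither $\delta$ nor the factor in (B) depends on $t$.

\textbf{Step 1) Description of one run.}
Let $\Gamma=\Nm(\bmu_*,\bS_*)$. Set $s_0=100\sqrt N$. Let $s_{i+1}=s_i/2$ while $s_i>1/\kappa$, and let the next and last level be $0$. There are $O(\ell)$ levels, and
\begin{equation}\label{eq-level}
(s_i-s_{i+1})\I\preceq\tfrac12(\bS_*+s_i\I).
\end{equation}
The Gaussian $\Nm({\bf 0},s_0\I)$ fits $\Nm(\bmu_*,\bS_*+s_0\I)$. Stage $i$ receives a candidate $\Nm({\bf m},\M)$ for level $s_i$ and produces one for level $s_{i+1}$, as follows.

Put $\M'=\M-(s_i-s_{i+1})\I$, and abandon the run unless $\M'\succ0$. Maintain a point $\hat a=(\hat\bmu,\hat\Z)$, initially zero, in the convex set $\mathcal K=\{\|\hat\Z\|_{\rm op}\le0.015\}\subset V$. Transform each sample $\x$ into
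\[
{\bf y}=(\M')^{-1/2}(\x+{\bm\xi}-{\bf m}),\qquad{\bf y}'={\bf y}/\sqrt2-\hat\bmu+{\bm\xi}',
\]
with fresh noise ${\bm\xi}\sim\Nm({\bf 0},s_{i+1}\I)$ and ${\bm\xi}'\sim\Nm({\bf 0},\I/2-\hat\Z)$.

Let $\lambda=\delta/1200$. The stage has $\lceil9R^2/\lambda^2\rceil$ steps. In each step, with probability $1/2$, do nothing. Otherwise, apply Lemma \ref{lem-step} to fresh samples ${\bf y}'$, and replace $\hat a$ by the nearest point of $\mathcal K$ to $\hat a+\lambda b$. At the end, the new candidate is the Gaussian that equals $\Nm(\sqrt2\hat\bmu,\I+2\hat\Z)$ in the coordinates ${\bf y}$.

The run outputs its last candidate. Its total number of steps is $m=\ell^{O(1)}$, which does not depend on $t$.

\textbf{Step 2) Good steps give a fit.}
Suppose that $\Nm({\bf m},\M)$ fits $\Nm(\bmu_*,\bS_*+s_i\I)$. By \eqref{eq-level}, $\M'\succeq0.495\,\M$. Also, $\bS_*+s_{i+1}\I-\M'=\bS_*+s_i\I-\M$. So for $\x\sim\Gamma$, the vector ${\bf y}$ has law $\Nm(\bmu_0,\I+\Z_0)$ with $\|(\bmu_0,\Z_0)\|\le3R$ and $\|\Z_0\|_{\rm op}\le0.03$. The vector ${\bf y}'$ has law $\Gamma_a$, where
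\[
a=a_0-\hat a,\qquad a_0=(\bmu_0/\sqrt2,\Z_0/2)\in\mathcal K .
\]
The transformed samples thus come from $\nu'+w\Gamma_a$. Both $\nu'$ and $a$ are determined by the state $({\bf m},\M,\hat a)$ and do not otherwise involve $w$.

Call a step \emph{good} if it does nothing when $a$ is small and uses a vector in \eqref{eq-good} otherwise. In the second case $\|a\|>1/300$. Projection onto $\mathcal K$ does not increase the distance to $a_0$, so the new value of $\|a\|^2$ is at most
\[
\|a\|^2-2\lambda\delta\|a\|+4\lambda^2\le\|a\|^2-4\lambda^2 .
\]
Along good steps, $a$ therefore stays admissible and is small at the end of the stage. Since $\I+2\hat\Z\succeq0.97\,\I$, the new candidate then fits $\Nm(\bmu_*,\bS_*+s_{i+1}\I)$. By induction, a run with only good steps outputs a fit for $\Gamma$.

\textbf{Step 3) Good runs are not too rare.}
Consider the chain that does nothing when $a$ is small, and otherwise draws $b$ from $\K_w$ and is killed with probability $1-|\K_w|$. Let $\St_w^j$ be the measure of its surviving state after $j$ steps. Applying (B) at each step gives
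\[
\St_w^j\le e^{C\ell^2j}\,\Q^j
\]
for a probability measure $\Q^j$ on states that does not depend on $w$.

Let $z_j(w)$ be the $\St_w^j$-measure of the states whose interval $\mathcal I$ contains $w$. By Fubini's theorem, $\E z_j(w)\le e^{C\ell^2j}\cdot4R^{-t}/\rho$. With $c_t=1/(100t^2)$, property (C) gives $|\St_w^{j+1}|\ge c_t(|\St_w^j|-z_j(w))$. Consequently,
\[
|\St_w^m|\ge c_t^m\Big(1-\sum_{j<m}c_t^{-j}z_j(w)\Big),\qquad
\E\sum_{j<m}c_t^{-j}z_j(w)\le\frac{4m}\rho\big(100t^2e^{C\ell^2}\big)^mR^{-t}.
\]
Take $t=\lceil C'm\ell^2\rceil$ for a large absolute constant $C'$. Then $t\ge9R^2+\ell$, and the last bound is at most $\eps/4$. By Markov's inequality, $|\St_w^m|\ge c_t^m/2$ with probability at least $1-\eps/2$ over $w$.

Fix such a $w$. By (A), an actual run has only good steps with probability at least $\exp(-mt^{O(1)})=\exp(-\ell^{O(1)})$. List the outputs of $\exp(\ell^{O(1)})$ independent runs. With probability at least $1-\eps/2$, one of them fits $\Gamma$. \qed

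\subsection{Proof of Lemma \ref{lem-step}}\label{sec-step}

Write $P=\nu+w\Gamma_a$, $a=(\bmu,\Z)$, $u=a/\|a\|$ and $\tau=\delta/(4\dim V)$. Then $1/\tau\le R^{49}N^2\le R^t$. The procedure tosses a fair coin and computes a polynomial $\hat h$ by Lemma \ref{lem-sample} in one of two modes.
\begin{itemize}
\item \emph{Low degree.} Take $D=4k$, $\Theta=8$, $\eta=\tau R^{-9k}$ and $\hat z=1$. Let $\hat h$ be the estimate of $h_{P/|P|}$.
\item \emph{High degree.} Take $D=2t+2$, $\Theta=R^{18t}$ and $\eta=R^{-8t}$. Guess $\hat z$ uniformly in $(0,2]$ and $j$ uniformly in $\{t,t+1\}$. Let $\hat h$ be the component of degree $j$ of the estimate of $h_P$.
\end{itemize}
It then picks $r$ uniformly in $\{1,\dots,t+1\}$, draws a random contraction $\Ct$, and returns
\[
b=\hat b+\xi,\qquad\hat b=\Ct T_r[\hat h]/\|\Ct T_r[\hat h]\|,
\]
where $\xi$ is uniform in the ball of radius $\delta/2$ in $V$. If the denominator vanishes, it returns $0$.

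Call a polynomial $h$ \emph{useful} if, for some $1\le r\le t+1$,
\begin{equation}\label{eq-useful}
|\ip{T_r[h],u^{\otimes r}}|\ge\max\big\{\beta^r\|T_r[h]\|,\ 80\cdot27^r\eta/\tau\big\}.
\end{equation}

\textbf{Step 1) If $\|a\|>R/3$, the low-degree polynomial $h=h_{P/|P|}$ is useful.}
Here we take $\mathcal I=\emptyset$. Let $f=h/64$ be the minimizer, and put $y=\bmu^{\rm T}\x+\x^{\rm T}\Z\x-\tr\Z$. Then $\E_\gamma y=0$ and
\[
\E_{\Gamma_a}y=\|a\|^2+\bmu^{\rm T}\Z\bmu\ge0.9\|a\|^2 .
\]
Since $\sqrt k\le\|a\|$, Lemma \ref{lem-std}(b) bounds the centered $L^{4k}$ norm of $y$ by $C\sqrt k\|a\|$ under both $\gamma$ and $\Gamma_a$. In particular, $\Gamma_a(y<\|a\|^2/2)\le(C/C_0)^{2k}$.

Apply \eqref{eq-opt} with $g=y^{2k}$. We have $P/|P|\ge\frac\alpha2\Gamma_a$, and $\chi(f)\ge1/4$ where $f\le1$. Hence
\[
\frac\alpha8\Big(\frac{\|a\|^2}2\Big)^{2k}\,\Gamma_a\big(\{f\le1,\ y\ge\|a\|^2/2\}\cap\Ball\big)\le16\big(C\sqrt k\|a\|\big)^{2k}.
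\]
Using $1/\alpha\le e^k$ and \eqref{eq-ball}, we conclude that
\[
\Gamma_a(f\le1)\le(C/C_0)^{2k}+e^{-R^2}\le3^{-8k}/100,
\]
where the last inequality fixes $C_0$. By Cauchy--Schwarz and Lemma \ref{lem-std}(a), the negative part of $f$ has $\Gamma_a$-mean at most $\frac1{10}\E_{\Gamma_a}|f|$. Therefore $\E_{\Gamma_a}f\ge0.8\,\E_{\Gamma_a}|f|\ge3/4$.

On the other hand, $\|f\|\le1/4$ by \eqref{eq-opt}. So the terms with $r\ge1$ in Lemma \ref{lem-taylor} sum to at least $1/2$, and some $1\le r\le4k$ has $\ip{T_r[f],a^{\otimes r}}\ge2^{-r-1}$. For this $r$,
\[
\ip{T_r[h],u^{\otimes r}}\ge32(6R)^{-r},\qquad\|T_r[h]\|\le16\cdot3^r,
\]
which implies \eqref{eq-useful}.

\textbf{Step 2) If $\|a\|\le R/3$, a high-degree polynomial is useful for most $w$.}
Since $a$ is not small, $\|\Z\|_{\rm op}>1/300$. By Lemma \ref{lem-phi}(b), there is $j\in\{t,t+1\}$, independent of $w$, with $\|\varphi_a^{[j]}\|\ge R^{-t}$. Define
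\begin{equation}\label{eq-affine}
h=h_\nu^{[j]}+\frac w2\varphi_a^{[j]} .
\end{equation}
Lemma \ref{lem-linear} gives $\|h-h_P^{[j]}\|\le\eta$, and hence $\|h\|\le3\Theta$. The quantity $\E_{\Gamma_a}h=\ip{h,\varphi_a^{[j]}}$ is affine in $w$ with slope $\|\varphi_a^{[j]}\|^2/2$. Thus, outside an interval $\mathcal I$ of length $4R^{-t}$,
\[
|\E_{\Gamma_a}h|\ge R^{-t}\|\varphi_a^{[j]}\|^2\ge R^{-3t}.
\]
By Lemma \ref{lem-taylor}, some $r\in[t/2,t+1]$ then satisfies
\[
|\ip{T_r[h],u^{\otimes r}}|\ge\frac{R^{-3t}}{(t+1)R^{t+1}}\ge R^{-5t},\qquad\|T_r[h]\|\le3^{t+2}\Theta\le R^{19t}.
\]
This implies \eqref{eq-useful}, because $\beta^r\le R^{-24t}$ and $\eta/\tau\le R^{-7t}$.

\textbf{Step 3) The measure $\K_w$ and properties (A) and (C).}
Set $\K_w=0$ for $w\in\mathcal I$. For other $w$, consider a guided execution of the procedure. It takes the mode, and the degree $j$, from Step 1 or Step 2. In the high-degree mode it conditions $\hat z$ to lie within $\eta/(8J)$ of $|P|$. It uses the guided contraction.

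Say that the execution \emph{succeeds} if three events occur: $r$ is the least index satisfying \eqref{eq-useful}; $\|\hat h-h\|\le2\eta$; and the conclusion of Lemma \ref{lem-round} holds for $T=T_r[h]$ and $E=T_r[\hat h-h]$. Let $\K_w$ be the law of $b$ restricted to success. By Lemmas \ref{lem-sample} and \ref{lem-round}, its mass is at least $\frac34\cdot\frac1{40(t+1)^2}$, which gives (C).

On success, $\|E\|\le2\cdot3^r\eta$, so \eqref{eq-useful} gives $\|\Ct E\|\le\tau\|\Ct T\|$. With $b^\circ=\Ct T/\|\Ct T\|$, we therefore have
\begin{equation}\label{eq-close}
\|\hat b-b^\circ\|\le2\tau,\qquad\ip{b^\circ,u}\ge2\delta .
\end{equation}
Since $2\tau\le\delta/2$, the output $b$ lies in \eqref{eq-good}.

The actual procedure makes the guided choices of mode, $j$ and $\hat z$ with probability at least $\eta/(64J)=\exp(-t^{O(1)})$. On success, the density of its vectors $g_i$ relative to the guided ones is at least
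\[
\exp\Big(-\frac12\sum_{i\le\iota}\ip{g_i,u}^2\Big)\ge e^{-8(t+1)\Lambda^2}.
\]
This gives (A).

\textbf{Step 4) Property (B).}
The low-degree mode uses $S\le e^{C\ell^2}$ samples. Given the number $i$ of samples that come from $\Gamma_a$, the law $\Q_i$ of the guided output does not depend on $w$. Hence $\K_w\le\sum_{i=0}^S\Q_i$, and we let $\Q$ be the average of the $\Q_i$.

In the high-degree mode, the guided law of $(r,\Ct)$ does not depend on $w$. By \eqref{eq-affine}, for every $w$ the unit vector $b^\circ$ lies in
\[
\operatorname{span}\big\{\Ct T_r[h_\nu^{[j]}],\ \Ct T_r[\varphi_a^{[j]}]\big\}.
\]
The unit sphere of this space has a $\tau$-net with at most $7/\tau$ points. Define $\Q$ by drawing $(r,\Ct)$, choosing a net point uniformly (or $0$ if the space is trivial), and adding a uniform vector from the ball of radius $\delta/2+3\tau$.

By \eqref{eq-close}, on success the ball of radius $\delta/2$ around $\hat b$ lies in one of these larger balls. The ratio of their volumes is $(1+6\tau/\delta)^{\dim V}\le e^{3/2}$. Success is independent of $\xi$, so $\K_w\le(7e^{3/2}/\tau)\,\Q\le e^{C\ell^2}\Q$. \qed

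\section{Related Works}\label{sec-related}

The results closest to Theorem \ref{thm-list} are the list-decoding algorithms for covariances \cite{IK} and subspaces \cite{BK}. They allow a fixed inlier fraction $\alpha$, but take time $N^{{\rm poly}(1/\alpha)}$ to obtain a spectral guarantee or a small subspace error.

The randomness of $w$ in Theorem \ref{thm-list} cannot be dropped for statistical query algorithms. The mixtures of \cite{DKS17} have $L$ components that are all thin in one hidden direction. For $N\ge L^{C}$, finding this direction requires queries of accuracy $N^{-\Omega(L)}$ or $\exp(N^{\Omega(1)})$ queries. A fit to the heaviest component, whose weight is at least $1/L$, would reveal it. The same instances show that the perturbation cannot be omitted from the example after Definition \ref{def-generic}. Related lattice-based hardness is proved in \cite{BRST}. Whether Theorem \ref{thm-main} holds for all fixed weights bounded below by $1/{\rm poly}(L)$ is not settled here. For equal weights, \cite{DKKLP} gives a statistical query lower bound of $N^{\Omega(\log L)}$.

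Several ingredients have precedents. Filtering with high-degree polynomials was used for list-decodable mean estimation in \cite{DKS18}. Relying on rare, favorable Gaussian vectors to round a tensor goes back to \cite{BKS}. Gradual improvement of a candidate from moments appears in \cite{LiLiang,CLS}. Decreasing noise levels with warm starts, and local polynomial approximation, are used in \cite{GKL}. Property (B) is a max-information bound in the spirit of \cite{DFHPRR}, and Definition \ref{def-generic} is a form of smoothed analysis \cite{ST}. The new elements are the linear response in Lemma \ref{lem-linear} and its use to keep an adaptive search nearly independent of the weight.

\section{Conclusion}\label{sec-concl}

With generic weights, arbitrary Gaussian mixtures can be learned in quasi-polynomial time, and they can be clustered in that time when their overlaps are polynomially small. The model is closed under linear maps, so the guarantee carries over to compressed data whenever compression keeps the overlaps small. This supplies an algorithmic counterpart to the restricted isometry property of subspaces. It remains open whether the running time can be made polynomial and whether the dependence on the condition number can be removed.

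\section{Appendix}

\subsection{Proof of Lemma \ref{lem-phi}}\label{app-phi}

(a) Gaussian integration gives
\[
\|\varphi_a\|^2=\det(\I-\Z^2)^{-1/2}\exp\big(\bmu^{\rm T}(\I-\Z)^{-1}\bmu\big).
\]
The Hermite moments of $\Gamma_a$ have generating function $\exp(\bmu^{\rm T}\vv+\vv^{\rm T}\Z\vv/2)$. So replacing $a$ by $(\sqrt2\bmu,2\Z)$ multiplies $\varphi_a^{[j]}$ by $2^{j/2}$, and the formula gives the first bound. For the second, exchange the roles of $\gamma$ and $\Gamma_a$. This amounts to applying the formula to $(-(\I+\Z)^{-1/2}\bmu,\ (\I+\Z)^{-1}-\I)$.

(b) Let $\vv$ be a unit eigenvector of $\Z$ with eigenvalue $z$, where $|z|\ge1/300$, and let $\mu=\vv^{\rm T}\bmu$. Let $e_j$ be the $\Gamma_a$-mean of the $j$th orthonormal Hermite polynomial of $\vv^{\rm T}\x$. Then $|e_j|\le\|\varphi_a^{[j]}\|$ and $e_0=1$. The generating function gives
\[
\sqrt{j+1}\,e_{j+1}=\mu e_j+z\sqrt j\,e_{j-1}.
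\]
With $A_j=\max(|e_j|,|e_{j+1}|)$, it follows for $j\ge1$ that
\[
|z|A_{j-1}\le(\sqrt2+|\mu|/\sqrt j)A_j\le\sqrt2\,e^{|\mu|/\sqrt{2j}}A_j .
\]
Hence $A_t\ge(|z|/\sqrt2)^te^{-|\mu|\sqrt{2t}}\ge(|z|/6)^t$. \qed

\subsection{Proof of Lemma \ref{lem-taylor}}

Let $\mathcal D_a=\bmu^{\rm T}\nabla+\frac12\tr(\Z\nabla^2)$. The identity $\E_{\Gamma_a}f=\sum_r\E_\gamma\mathcal D_a^rf/r!$ holds for $f=e^{\vv^{\rm T}\x}$. Comparing Taylor coefficients in $\vv$ proves it for polynomials.

The $r$th term is the pairing of $a^{\otimes r}$ with a tensor over $\RR^N\oplus\RR^{N\times N}$. Each block of this tensor with $i$ matrix slots equals $2^{-i}\E_\gamma\nabla^{r+i}f/r!$. Let $T_r[f]$ be its orthogonal projection onto $V^{\otimes r}$. Since $\|\E_\gamma\nabla^jf\|^2=j!\,\|f^{[j]}\|^2$, only degrees $r\le j\le2r$ contribute, and
\[
\|T_r[f]\|^2\le\sum_{i=0}^r\binom ri4^{-i}\frac{(2r)!}{(r!)^2}\|f\|^2\le5^r\|f\|^2 .
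\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem-round}}

Draw all of $g_1,\dots,g_r$. Let $T_i$ and $E_i$ be the contractions of $T$ and $E$ with $g_1,\dots,g_i$, and put $y_i=\ip{T_i,u^{\otimes(r-i)}}$. Let $T_i(u)$ be the contraction of the first remaining slot with $u$. Call an index $i<r$ \emph{heavy} if $\|T_i(u)\|\ge\|T_i\|/\Lambda$.

Condition on $g_1,\dots,g_i$. Then $y_{i+1}$ is a centered Gaussian with standard deviation at least $\Lambda|y_i|$. A standard Gaussian $\zeta$ satisfies $\E|\zeta|^{-2/3}<2^{4/3}$. So H\"older's inequality gives, for any random variable $X\ge0$,
\begin{equation}\label{eq-holder}
\E\sqrt{X/|y_{i+1}|}\le2(\E X^2)^{1/4}(\Lambda|y_i|)^{-1/2}.
\end{equation}

If $i$ is not heavy, then $\E\|T_{i+1}\|^2=\|T_i\|^2+\Lambda^2\|T_i(u)\|^2\le2\|T_i\|^2$. By \eqref{eq-holder}, the conditional mean of $(\|T_{i+1}\|/|y_{i+1}|)^{1/2}$ is then at most $\frac{\sqrt\beta}2(\|T_i\|/|y_i|)^{1/2}$. Since $\|T_0\|/|y_0|\le\beta^{-r}$ and $\|T_r\|=|y_r|$, the probability that no index is heavy is at most $2^{-r}\le1/2$.

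In all cases $\E\|E_{i+1}\|^2\le2\Lambda^2\|E_i\|^2$. Iterating \eqref{eq-holder} gives $\E(\|E_i\|/|y_i|)^{1/2}\le3^i(\|E\|/|y_0|)^{1/2}$. By Markov's inequality, except with probability $1/4$,
\[
\|E_i\|/|y_i|\le4\cdot9^r\|E\|/|y_0|\quad\text{for all }i<r .
\]
Also, $\sum_{i\le r}\ip{g_i,u}^2\le16r\Lambda^2$ except with probability $1/8$. Thus, with probability at least $1/(8r)$, both bounds hold and $\iota$ is heavy.

Given this, $\ip{\Ct T,u}$ is a centered Gaussian with standard deviation $\|T_\iota(u)\|\ge|y_\iota|$. Moreover, $\E\|\Ct T\|^2=\|T_\iota\|^2$ and $\E\|\Ct E\|^2=\|E_\iota\|^2$. With probability at least $0.3-2/25>1/5$, we therefore have
\[
\ip{\Ct T,u}\ge\tfrac12\|T_\iota(u)\|,\qquad\|\Ct T\|\le5\|T_\iota\|,\qquad\|\Ct E\|\le5\|E_\iota\| .
\]
These inequalities imply the lemma. \qed

\subsection{Proof of Lemma \ref{lem-sample}}\label{app-sample}

The space $\Pol_D$ has at most $(N+1)^D$ orthonormal Hermite polynomials, each bounded by $(B+D)^D$ on $\Ball$. Hence $|g|\le J\|g\|$ on $\Ball$ for all $g\in\Pol_D$.

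Let $\hat P$ put mass $\hat z/S$ on each sample. Its objective is $\Theta^2$-strongly convex, so $\|h_{\hat P}-h_P\|$ is at most the norm of its gradient at $f_P$. By \eqref{eq-opt}, this gradient is the functional $g\mapsto\int_\Ball\chi(f_P)\,g\,d(P-\hat P)$. Its norm has root mean square at most
\[
J\big|\hat z-|P|\big|+2J/\sqrt S\le\eta/4 .
\]
Thus $\|h_{\hat P}-h_P\|\le\eta/2$ with probability at least $3/4$. The objective has condition number at most $1+J^2$, so gradient descent finds $h_{\hat P}$ within $\eta/2$ in time $S^{O(1)}$. \qed

\subsection{Proof of Corollary \ref{cor-sub}}\label{app-cor}

The Bayes error is at most $L$ times the largest overlap. By Theorem \ref{thm-main}(b) with $\eps/4$ in place of $\eps$, it is enough to bound the overlaps by $(\alpha\eps/4)^{C_1}$, possibly after adding noise. In each case the covariances will have eigenvalues between $e^{-O(\ell)}$ and $e^{O(\ell)}$, so a rescaling gives \eqref{eq-bounds}. For centered Gaussians $\Gamma,\Gamma'$ with covariances ${\bf S},{\bf S}'$, put
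\[
A=\int\sqrt{\Gamma\Gamma'}=\det(\I-{\bf W}^2)^{1/4},\qquad{\bf W}=({\bf S}+{\bf S}')^{-1/2}({\bf S}-{\bf S}')({\bf S}+{\bf S}')^{-1/2}.
\]
Then $A^2/2\le\ov(\Gamma,\Gamma')\le A$.

(i) Splitting $\RR^N$ into the planes of principal vectors shows that $-2\ln A$ equals the sum in the statement. This proves sufficiency. Conversely, an error of at most $\eps$ forces $\alpha A^2/4\le\eps$. For $\eps\le\alpha^2/16$, the sum is then at least $\ln\frac\alpha{4\eps}\ge\frac13\ln\frac1{\alpha\eps}$.

(ii) For each pair, choose a unit vector $\x\in\X_i$ at distance at least $1/(\kappa\sqrt d)$ from $\X_j$. Choose a unit vector $\vv\perp\bPhi\X_j$ as a function of $\bPhi|_{\X_j}$. Given this restriction, $\vv^{\rm T}\bPhi\x$ is a centered Gaussian with variance at least $1/(\kappa^2dn)$. So with probability at least $1-\eps/4$, we have $|\vv^{\rm T}\bPhi\x|\ge e^{-C\ell}$ for all pairs and $\|\bPhi\|_{\rm op}\le e^{C\ell}$. Add $\Nm({\bf 0},s^2\I)$ to the data. Along $\vv$, cluster $j$ has standard deviation $s$, and cluster $i$ has standard deviation at least $e^{-C\ell}$. Their overlap is therefore at most $(2se^{C\ell})^{1/2}$, and some $s=e^{-O(\ell)}$ suffices.

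(iii) The singular values of an $n\times q$ matrix with independent $\Nm(0,1)$ entries, $q\le n$, lie in $[\sqrt n-\sqrt q-s,\sqrt n+\sqrt q+s]$ with probability at least $1-2e^{-s^2/2}$ \cite{DS}. Hence, with probability at least $1-\eps/4$, the singular values of $\bPhi$ on every $\X_i+\X_j$ lie in $[1/2,2]$, and $\|\bPhi\|_{\rm op}^2\le9N/n$. Add $\Nm({\bf 0},\I)$ to the data. The covariances then lie between $\I$ and $(5+9\sigma^2N/n)\I$. Two of them differ in Frobenius norm by at least $\|{\bf P}_i-{\bf P}_j\|_{\rm F}/4=\sqrt2\,\dist(\X_i,\X_j)/4$. Therefore
\[
-\ln A\ge\tfrac14\|{\bf W}\|_{\rm F}^2\ge c\,\dist^2(\X_i,\X_j)/(1+\sigma^2N/n)^2,
\]
which gives the required bound. \qed

\end{document}
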